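\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\cA}{\mathcal A}\newcommand{\cS}{\mathcal S}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}\newcommand{\cG}{\mathcal G}\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\ep}{\epsilon}
\newcommand{\adeg}{\widehat{\deg}\,}\newcommand{\avol}{\widehat{\mathrm{vol}}}
\newcommand{\Part}[1]{\bigskip\noindent{\bf #1}}
\newtheorem*{thmA}{Theorem A}\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}

\title[Artin $L$-functions and Teichm\"uller curves]{Derivatives of Artin $L$-functions and arithmetic volumes of Teichm\"uller curves}
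\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

The constant term of the height generating series of Kudla, Rapoport and Yang \cite{KRY1} is governed by the arithmetic self-intersection of the Hodge bundle. On the modular curve, for the bundle $\hat\omega$ of weight $2$ forms with its Petersson metric, this number was found by Bost and K\"uhn \cite{K}, cf.\ \cite[(0.17)]{KRY1}:
\[
\langle\hat\omega,\hat\omega\rangle=-\deg(\omega)\Big(1+2\,\frac{\zeta'(-1)}{\zeta(-1)}\Big).\tag{0.1}
\]
Similar formulas are now known for many Shimura varieties \cite{KRY2}, \cite{BBK}, \cite{Ho}, \cite{BH}, \cite{Y}. Their proofs use Eisenstein series, Borcherds products or special cycles, and so depend on the arithmeticity of the uniformizing group. In this paper we show that (0.1) has a counterpart on \emph{every} curve which carries a family of abelian varieties with real multiplication. The family may degenerate, and the totally real field is arbitrary. As a consequence we obtain, up to logarithms of primes, the arithmetic volumes of all Teichm\"uller curves. Their Fuchsian groups are in general not arithmetic, and the answer involves their Lyapunov exponents.

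Here are the precise statements.

Let $F$ be a totally real field of degree $g$, with ring of integers $O$ and discriminant $d_F$. Let $\tilde F\subset\bar\Q$ be its Galois closure. The group $G=\mathrm{Gal}(\tilde F/\Q)$ acts on $\Sigma=\mathrm{Hom}(F,\bar\Q)$. We fix $\sigma\in\Sigma$.

Let $\cZ$ be a normal projective arithmetic surface over $O_K$, where $K\supset\tilde F$. Let $\cA$ be a semi-abelian scheme of relative dimension $g$ over $\cZ$ which is generically abelian and has an action of $O$. For $\tau\in\Sigma$ let $\cL_\tau(\cA)$ be the $\tau$-eigenbundle of the Hodge bundle, and put
\[
\omega_\tau=\cL_\tau(\cA)\otimes\cL_\tau(\cA^t).\tag{0.2}
\]
This line bundle has a canonical Petersson metric, which is singular where $\cA$ degenerates. Write $\deg\omega_\tau$ for its degree on the generic fiber. For an irreducible character $\chi$ of $G$ let
\[
n_\chi=\frac1{|G|}\sum_{\gamma\in G}\chi(\gamma)\deg\omega_{\gamma\sigma}.\tag{0.3}
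\]
We divide arithmetic intersection numbers by $[K:\Q]$, and we put $\R_m=\R/\sum_{p\mid m}\Q\log p$.

\begin{thmA}
In $\R_{2d_F}$,
\[
\langle\hat\omega_\sigma,\hat\omega_\sigma\rangle=-\deg\omega_\sigma-2\sum_\chi n_\chi\,\frac{L'(-1,\chi)}{L(-1,\chi)} .
\]
\end{thmA}

Thus the left side, which depends a priori on the integral model and on the period maps of all Galois conjugates of the curve, is determined by the $g$ integers $\deg\omega_\tau$.

Theorem A has the shape predicted in degree two by the conjecture of Maillot and R\"ossler \cite{MR1}, \cite{MR2}. They prove cases of their conjecture for abelian fields and for families without degeneration, using the equivariant arithmetic Riemann--Roch theorem. For semi-abelian schemes they leave even the precise formulation open, see the introduction of \cite{MR2}. Degenerations cannot be avoided in our application, because a Teichm\"uller curve is never complete.

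Let $C^\circ$ be a hyperbolic curve over $\bar\Q$, with compactification $C$ and set of cusps $B$. At each complex place, give $\Omega=\Omega^1_C(\log B)$ the hyperbolic metric $\|dt\|=2\,\mathrm{Im}\,t$, where $t$ is a uniformizing variable in the upper half plane. The normalized arithmetic volume
\[
\avol(C^\circ)=\langle\hat\Omega,\hat\Omega\rangle/\deg\Omega\ \in\ \R\big/\textstyle\sum_p\Q\log p\tag{0.4}
\]
does not depend on the choice of an integral model, and is unchanged under finite \'etale covers. A Teichm\"uller curve with trace field $F$ has one Lyapunov exponent $\lambda_\tau$ for each $\tau\in\Sigma$, attached to the Galois conjugates of its uniformizing representation. If $\sigma$ is the uniformizing embedding, then $\lambda_\sigma=1$.

\begin{thmB}
For every Teichm\"uller curve $C^\circ$,
\[
\avol(C^\circ)=-1-\frac2{|G|}\sum_\chi\Big(\sum_{\gamma\in G}\chi(\gamma)\lambda_{\gamma\sigma}\Big)\frac{L'(-1,\chi)}{L(-1,\chi)} .
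\]
The same formula holds for every curve with a modular embedding in the sense of section 11.
\end{thmB}

For $F=\Q(\sqrt D)$, with exponents $1$ and $\lambda$, this reads
\[
\avol(C^\circ)=-1-(1+\lambda)\frac{\zeta'(-1)}{\zeta(-1)}-(1-\lambda)\frac{L'(-1,\chi_D)}{L(-1,\chi_D)}.\tag{0.5}
\]
For the Weierstrass curves of nonsquare discriminant in genus $2$ one has $\lambda=\frac13$ \cite{Ba}. For the Prym curves in genus $3$ and $4$ one has $\lambda=\frac15$ and $\frac17$ \cite{M2}. The value $\lambda=1$ gives back (0.1). The closest earlier result for nonarithmetic groups is that of Andreasson and Berman \cite{AB}, who treat the projective line with three orbifold points by a different method.

The proof of Theorem A compares the given curve with the modular curve on a surface containing both. On this surface $L=\cL_\sigma$ is nef and $L^2=0$. If the metrized bundle $\hat L$ were arithmetically nef, the Hodge index theorem would show that the ratio of $\hat L^2$ to $\deg L$ is the same on all curves. It is not nef, because of the supersingular strata in characteristic $p$. We correct it at each prime $p\le1/\ep$ by a vertical divisor of size $O(1/p)$, and we regularize its metric at the boundary. After adding $\ep$ times an ample bundle, and a constant of size $\log(1/\ep)$, the result is nef. This loss is small enough for the Hodge index argument to survive. The correction at $p$ changes the self-intersection by exactly the logarithmic derivative of an Euler factor at $s=2$.

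Several ingredients are adapted from other work. The appearance of Euler factors is a degree two analogue of Colmez's computation of $p$-adic periods of CM abelian varieties \cite{C}. At the primes dividing $2d_F$ we use the Hodge--Tate modification of the Hodge bundle \cite{Fa}, \cite{PS}. Our bound for heights of points uses Bost's slope method \cite{Bo1}, and the regularization follows \cite{BK}. The use of modular curves inside a Hilbert modular variety to fix the constant goes back to \cite{BBK}.

We do not determine the coefficients of $\log p$ for $p\mid 2d_F$. Nor do we prove the general conjecture of Maillot and R\"ossler. Our result is numerical, and the method does not reach eigenspaces of arbitrary rank.

\medskip\noindent{\bf Contents}\smallskip

\noindent Part I. Arithmetic geometry\\
1. Families with real multiplication\\
2. The Hodge bundles\\
3. Arithmetic intersection numbers\\
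Part II. Artin $L$-functions\\
4. Logarithmic derivatives\\
5. The main identity\\
Part III. Computations: geometric\\
6. Contributions of odd unramified primes\\
7. Contributions of the remaining primes\\
8. Heights of points\\
Part IV. Computations: analytic\\
9. Archimedean contributions\\
10. Passage to the limit\\
11. Hyperbolic metrics

\Part{Part I. Arithmetic geometry}

\section{Families with real multiplication}

An \emph{arithmetic variety} is a normal integral scheme $\cS$, flat and projective over $O_K$, whose generic fiber $S$ is geometrically connected. We always assume $\tilde F\subset K\subset\bar\Q$. An \emph{alteration} is a surjective, generically finite morphism of arithmetic varieties; here $K$ may grow.

A \emph{family} over $\cS$ is a semi-abelian scheme $\cA$ of relative dimension $g$, generically abelian, with an action of $O$. The character group of the toric part of a fiber is a torsion free $O$-module. Hence each fiber is either an abelian variety or a torus. We write $B\subset S$ for the locus of toric fibers.

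We use three standard facts.
\begin{enumerate}
\item[(a)] A homomorphism between the generic fibers of two semi-abelian schemes over $\cS$ extends uniquely to $\cS$ \cite[I.2.7]{FC}.
\item[(b)] The dual of the generic fiber of $\cA$ extends to a semi-abelian scheme $\cA^t$ \cite[IV.7.1]{MB}.
\item[(c)] An abelian variety over the function field of $\cS$ extends to a semi-abelian scheme over an alteration of $\cS$ (Gabber's lemma \cite{D}).
\end{enumerate}

\section{The Hodge bundles}

Let $\E$ be the dual of $\mathrm{Lie}\,\cA$. Let $\cL_\tau$ be its largest torsion free quotient on which $O$ acts through $\tau$. Over $O_K[1/d_F]$, the bundle $\E$ is the direct sum of the line bundles $\cL_\tau$. After a normalized blow-up with center above $d_F$, we may assume that all $\cL_\tau(\cA)$ and $\cL_\tau(\cA^t)$ are invertible. Write $L_\tau$ for the generic fiber of $\cL_\tau$.

At a complex point with abelian fiber $A$, the line $L_\tau(A^t)$ is dual to $H^1(A,\cO)_\tau$. The metric on $\omega_\tau$ is
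\[
\|\alpha\otimes\beta\|=|\beta(\bar\alpha)| .\tag{2.1}
\]
An $O$-linear isogeny induces an isometry of the bundles $\omega_\tau$ on $S$. This extends to an isomorphism away from the primes dividing $d_F$ or the degree. For $\cA=\mathcal E\otimes O$, with $\mathcal E$ of relative dimension one, $\hat\omega_\tau$ is the bundle $\hat\omega$ of (0.1) away from $d_F$.

Suppose that the generic fiber of $\cA$ has an $O$-linear polarization whose degree divides a power of $d_F$. We then call the family \emph{polarized}. In this case $\omega_\tau\simeq\cL_\tau^{\otimes2}$ away from $d_F$, and (2.1) defines a metrized bundle $\hat L_\tau$. Up to a universal constant factor, its metric is dual to the Riemann form. We write $\hat L=\hat L_\sigma$, $\cL=\cL_\sigma$ and $L=L_\sigma$.

Assume that $S$ is smooth and that $B$ is a divisor with simple normal crossings, given locally by $q_1\cdots q_r=0$. The bundle $\E$ is the canonical extension of the Hodge bundle. By the nilpotent orbit theorem, a local generator of $\omega_\sigma$ has norm $|u|\,y$, where $u$ is a holomorphic unit and
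\[
y=\mathrm{Im}\,t>0,\qquad t=\sum_j\frac{a_j}{2\pi i}\log q_j+(\text{holomorphic}),\qquad a_j\ge0.\tag{2.2}
\]
Here $t$ is the period map of the $\sigma$-eigenspace.

Put $dd^c=\frac i\pi\partial\bar\partial$, and let $\hat M(f)$ denote $\hat M$ with its metric multiplied by $e^{-f}$. Choose a smooth metric on $\cL$, giving $\hat L_0$ with Chern form $\theta$, and write
\[
\hat L=\hat L_0(\varphi),\qquad \mu=\theta+dd^c\varphi .
\]
Locally $\varphi+\frac12\log y$ is smooth. From (2.2) we read off the following.

\begin{lemma}\label{growth}
The function $\varphi$ is bounded above, and locally $\varphi=O(\log\log|q_1\cdots q_r|^{-1})$ along $B$. The forms $d\varphi$ and $\mu$ are bounded for a metric of Poincar\'e type along $B$. The current $\mu$ is positive and has no mass on $B$. Outside $B$, $\mu\wedge\mu=0$.\qed
\end{lemma}

The next lemma is a familiar consequence of the partial Hasse invariants \cite{GO}. For a place $v$ of $K$ above $p\nmid d_F$, let $\Fr_v\in G$ be the arithmetic Frobenius, and write $\tau'=\Fr_v^{-1}\tau$.

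\begin{lemma}\label{hasse}
Let the family be polarized, and let $v\mid p$ with $p\nmid d_F$.

{\rm(i)} If $\cH\pm\cL_\tau$ is ample for all $\tau$, then $\cL+\frac1p\cH$ is nef on the fiber $\cS_v$.

{\rm(ii)} $\cL^2\cdot V=0$ for every integral surface $V\subset\cS_v$.
\end{lemma}

\begin{proof}
On $\cS_v$ the Verschiebung gives maps $h_\tau:\cL_\tau\to\cL_{\tau'}^{\otimes p}$. They are invertible at toric fibers. On the zero locus of $h_\tau$, the line $\cL_\tau\subset H^1_{dR,\tau}$ is the kernel of Verschiebung, hence the image of Frobenius. By the polarization, it is therefore isomorphic there to $\cL_{\tau'}^{\otimes(-p)}$.

For an integral curve $\Gamma\subset\cS_v$, it follows that either $p\,\cL_{\tau'}\cdot\Gamma\ge\cL_\tau\cdot\Gamma$ or $p\,\cL_{\tau'}\cdot\Gamma=-\cL_\tau\cdot\Gamma$. This gives (i). It also follows that $(p\cL_{\tau'}+\cL_\tau)(p\cL_{\tau'}-\cL_\tau)\cdot V=0$. Thus $\cL_\tau^2\cdot V=p^2\cL_{\tau'}^2\cdot V$, and going around a Frobenius orbit gives (ii).
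\end{proof}

\section{Arithmetic intersection numbers}

All metrics are invariant under complex conjugation. Arithmetic intersection numbers and integrals over $\cS(\C)$ are divided by $[K:\Q]$.

On an arithmetic surface, the self-intersection for the singular metric is
\[
\langle\hat L,\hat L\rangle=\hat L_0^2+\int\varphi\,(\theta+\mu),\tag{3.1}
\]
and similarly for $\hat\omega_\sigma$. This is the pairing of \cite{Bo3} and \cite{K}. When $S$ is a surface and $\hat M$ has a smooth metric, we define
\[
\hat L^2\cdot\hat M=\hat L_0^2\cdot\hat M+\int\varphi\,(\theta+\mu)\wedge c_1(\hat M).\tag{3.2}
\]
Choose cutoff functions $\chi_k$ which vanish near $B$ and tend to $1$ outside $B$, with $d\chi_k$ and $dd^c\chi_k$ uniformly bounded in the Poincar\'e metric. For instance, one can take products of fixed smooth functions of $\log\log\|s_j\|^{-1}-k$, where the sections $s_j$ define the components of $B$. By Lemma \ref{growth} and dominated convergence, we may integrate by parts. So $\varphi(\theta+\mu)$ can be replaced in (3.1) and (3.2) by
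\[
2\varphi\,\theta-d\varphi\wedge d^c\varphi.\tag{3.3}
\]
In the same way $L^2=\int\theta^2=\int\mu^2=0$.

\begin{lemma}\label{restrict}
Let the family be polarized. Let $Z\subset S$ be a smooth geometrically connected curve which meets $B$ transversally at smooth points of $B$, and let $\cZ$ be the normalization of its closure. If $\hat M$ has generic fiber $\cO(Z)$, then
\[
\hat L^2\cdot\hat M=\langle\hat L,\hat L\rangle_{\cZ}\qquad\text{in }\R_{d_F}.
\]
\end{lemma}

\begin{proof}
Let $s$ be the canonical section, and put $f=-\log\|s\|$. By Lemma \ref{hasse}(ii), the vertical part of $\mathrm{div}(s)$ contributes nothing in $\R_{d_F}$. Hence
\[
\hat L_0^2\cdot\hat M=(\hat L_0^2)_{\cZ}+\int f\,\theta^2 .
\]
Since $dd^cf=c_1(\hat M)-\delta_Z$, we have
\[
\int\chi_k\varphi\,(\theta+\mu)\wedge\big(c_1(\hat M)-\delta_Z\big)=\int f\,dd^c(\chi_k\varphi)\wedge(\theta+\mu).
\]
By transversality, $|f|(1+|\varphi|)$ is integrable for the Poincar\'e volume. The right side therefore tends to $\int f(\mu^2-\theta^2)=-\int f\theta^2$. Adding the two identities proves the lemma.
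\end{proof}

We call a $\Q$-line bundle with a continuous metric \emph{nef} if it is nef on all fibers, its curvature current is positive, and all algebraic points have nonnegative height. The metrics to which we apply this notion are pulled back from ample bundles on smooth varieties, so they are uniform limits of smooth semipositive metrics. Intersection numbers of nef bundles are nonnegative \cite{Z}. We need the arithmetic Hodge index theorem in the following form.

\begin{theorem}[{\cite[Theorem 1.3]{YZ}}]\label{index}
Let $\cS$ be an arithmetic variety with $\dim S=2$, and let $\hat N$ be nef with $N$ big on $S$. The quadratic form $\hat X\mapsto\hat X^2\cdot\hat N$ is negative semidefinite on the differences of nef bundles which satisfy $X\cdot N=0$ on $S$.
\end{theorem}

\Part{Part II. Artin $L$-functions}

\section{Logarithmic derivatives}

For a function $d:\Sigma\to\Q$, define a class function on $G$ and a set of coefficients by
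\[
a_d(\gamma)=\frac1{|G|}\sum_{h\in G}d(h\gamma h^{-1}\sigma),\qquad n_\chi(d)=\frac1{|G|}\sum_{\gamma\in G}\chi(\gamma)\,d(\gamma\sigma).
\]
Then $a_d=\sum_\chi n_\chi(d)\bar\chi$. Artin $L$-functions are formed with the arithmetic Frobenius. Put
\[
T(d)=\sum_{p\nmid d_F}\sum_{k\ge1}\frac{a_d(\Fr_p^k)}{p^{2k}}\log p,\qquad R(d)=\sum_\chi n_\chi(d)\frac{L'(-1,\chi)}{L(-1,\chi)}.\tag{4.1}
\]

\begin{lemma}\label{fe}
If $d(\sigma)=0$, then $T(d)=R(d)$ in $\R_{d_F}$.
\end{lemma}

\begin{proof}
Every $\chi$ is totally even, so its gamma factor is that of $\zeta(s)^{\chi(1)}$. The functional equation shows that $L(-1,\chi)$ is finite and nonzero, and that
\[
\frac{L'}{L}(-1,\chi)+\frac{L'}{L}(2,\bar\chi)=-\log f_\chi+\chi(1)\Big(\frac{\zeta'}{\zeta}(-1)+\frac{\zeta'}{\zeta}(2)\Big),
\]
where $f_\chi$ is the conductor. Multiply by $n_\chi(d)$ and sum over $\chi$. The last term disappears, since $\sum n_\chi(d)\chi(1)=d(\sigma)=0$.

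The conductors and the ramified Euler factors involve only primes $p\mid d_F$. They contribute rational multiples of $\log p$, because $a_d$ and the Artin characters are rational valued. The remaining Euler factors give $-T(d)$.
\end{proof}

\section{The main identity}

\begin{theorem}\label{main}
Let $\cA$ be a polarized family over $\cS$. Assume that $S$ is a smooth surface, that $B$ has simple normal crossings, and that $L$ is not numerically trivial. Let $\hat M$ be a line bundle on $\cS$ with a smooth metric, and put $d(\tau)=L_\tau\cdot M$. If $d(\sigma)=0$, then
\[
\hat L^2\cdot\hat M+T(d)=0\qquad\text{in }\R_{2d_F}.
\]
\end{theorem}

The proof occupies sections 6--10.

\begin{proof}[Proof of Theorem A]
For a family over an arithmetic surface $\cZ$, put
\[
E(\cZ)=\langle\hat\omega_\sigma,\hat\omega_\sigma\rangle+\deg\omega_\sigma+2R(\tau\mapsto\deg\omega_\tau).
\]
Under an alteration, $E$ is multiplied by the geometric degree. By (a) of section 1, its class in $\R_{d_F}$ depends only on the generic fiber $Z$ and the family over it. An isogeny of degree $m$ does not change its class in $\R_{md_F}$.

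Fix a prime $\ell\nmid2d_F$. We will show that $E(\cZ)=0$ in $\R_{2md_F}$ for some $m$ prime to $\ell$. Since $\ell$ is arbitrary and the logarithms of the primes are linearly independent over $\Q$, this suffices.

Let $X=\Gamma(4)\backslash\mathfrak H^g$, where $\Gamma(4)\subset\mathrm{SL}_2(O)$. This is a component of a fine moduli space over $\bar\Q$. It carries the abelian scheme $\C^g/(Ot+O)$, with the polarization of degree $d_F^2$ given by the trace form. On the diagonal modular curve $\Delta\to X$, this abelian scheme is $\mathcal E\otimes O$. All the degrees $\deg\omega_\tau$ are equal there, so (0.1) says that $E(\Delta)=0$ in $\R_{d_F}$.

The homology of a complex abelian fiber over $Z$ is a projective $O$-module of rank $2$. By weak approximation, it has a free submodule of index $m$ prime to $\ell$, with a basis that is positively oriented at every real place of $F$. After a finite cover of $Z$, the family has an $O$-linear polarization \cite[\S1]{Ra}, and the monodromy preserves this submodule and lies in $\Gamma(4)$. So, up to an isogeny of degree $m$, the family is pulled back by a map $Z\setminus B\to X$, which is defined over $\bar\Q$.

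If this map is constant, then $\hat\omega_\sigma$ comes from the base and all terms of $E$ vanish. If $g=1$, then $X=\Delta$ and we are done. Otherwise choose an irreducible surface in $X$ containing the images of $Z$ and $\Delta$.

By (c), an alteration $\cS$ of a projective model of this surface carries a polarized family. Replace $Z$ and $\Delta$ by curves of $S$ which dominate their images; this changes $E$ only by nonzero rational factors. After enlarging $K$ and blowing up, we may assume that $S$ is smooth and that $B\cup Z\cup\Delta$ has simple normal crossings. We may also assume that $\cO(Z)$ and $\cO(\Delta)$ extend to $\cS$. Take
\[
M=\cO\big((L\cdot\Delta)\,Z-(L\cdot Z)\,\Delta\big).
\]
Then $L\cdot M=0$. Recall that $\hat\omega_\sigma=2\hat L$ away from $d_F$. Lemma \ref{restrict}, Lemma \ref{fe} and Theorem \ref{main} give
\[
(L\cdot\Delta)\,E(Z)-(L\cdot Z)\,E(\Delta)=4\big(\hat L^2\cdot\hat M+R(d)\big)=0\qquad\text{in }\R_{2d_F}.
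\]
Since $L\cdot\Delta>0$ and $E(\Delta)=0$, the theorem follows.
\end{proof}

\Part{Part III. Computations: geometric}

\medskip
Until the end of section 10 we keep the hypotheses of Theorem \ref{main}. Fix a nef bundle $\hat H$ on $\cS$, with smooth K\"ahler Chern form $\varpi$, such that all $\cH\pm\cL_\tau$ are ample. Intersection numbers on an alteration of $\cS$ are scaled so that pullback preserves them. The letter $C$ denotes constants which depend only on the fixed data.

\section{Contributions of odd unramified primes}

Let $p\nmid2d_F$. Put $P=\mathrm{div}(p)$ and $\kappa=1/(p-1)$.

\begin{prop}\label{good}
On an alteration of $\cS$ there is a $\Q$-Cartier divisor $D_p$, with $-\kappa P\le D_p\le\kappa P$, such that $\cL-D_p$ is nef on the fibers above $p$ and
\[
\big((\hat L_0-D_p)^2-\hat L_0^2\big)\cdot\hat M=\sum_{k\ge1}\frac{a_d(\Fr_p^k)}{p^{2k}}\log p .
\]
\end{prop}

Choose a subgroup isomorphic to $O/pO$ in the geometric generic fiber of $\cA$. By (a) and (c), after an alteration there are a family $\cA'$ and $O$-linear maps
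\[
\cA\xrightarrow{\ \alpha\ }\cA'\xrightarrow{\ \beta\ }\cA,\qquad\beta\alpha=p,
\]
whose generic kernels are both isomorphic to $O/pO$. We may assume that $K$ contains the $(q-1)$-th roots of unity, for the cardinality $q$ of each residue field of $O$ above $p$. We work over the localization of $O_K$ at one place $v\mid p$, and write $\Fr=\Fr_v$.

Let $\delta_\tau$ be the divisor of $\alpha^*:\cL'_\tau\to\cL_\tau$, and let $\gamma_\tau=P-\delta_\tau$ be the divisor of $\beta^*$. Define
\[
w_\tau=\sum_{k\ge1}p^{-k}\delta_{\Fr^k\tau}.
\]
This is a $\Q$-Cartier divisor, because the sequence $\Fr^k\tau$ is periodic. It satisfies
\[
p\,w_{\tau'}=w_\tau+\delta_\tau,\qquad0\le w_\tau\le\kappa P.\tag{6.1}
\]

\begin{lemma}\label{ray}
The $\Q$-line bundle $\cL_\tau+w_\tau$ is trivial on $\delta_\tau$, and $\cL_\tau-\delta_\tau-w_\tau$ is trivial on $\gamma_\tau$.
\end{lemma}

\begin{proof}
Let $\mathfrak p\mid p$ be the prime of $O$ determined by $\tau$ and $v$, and put $q=|O/\mathfrak p|$. Let $\cG$ be the $\mathfrak p$-part of $\ker\alpha$. It is flat, separated and quasi-finite, of generic rank $q$. The locus $U$ where its fibers have rank $q$ is open, and $\cG$ is finite over $U$ \cite[II.1.19]{DR}.

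We claim that $U$ contains the support of $\delta_\tau$. It contains all points with abelian fiber. At a point $s$ of $\delta_\tau$ with toric fiber, $\cG_s$ is a nonzero $O$-stable subgroup of $\cA_s[\mathfrak p]$. The latter is of multiplicative type, and its character group is a line over $O/\mathfrak p$. So $\cG_s=\cA_s[\mathfrak p]$ has rank $q$.

Over $U$ we apply Raynaud's classification \cite[1.2.2, 1.4.1]{R}. The algebra of $\cG$ is generated by line bundles $\cN_\rho$, indexed by the Frobenius orbit of $\tau$, on which $(O/\mathfrak p)^\times$ acts by the Teichm\"uller lift of $\rho$. The relations are given by maps $\cN_{\rho'}^{\otimes p}\to\cN_\rho$. The conormal module of the identity of $\cG$ is the sum of their cokernels.

This module is also the $\mathfrak p$-part of $\E/\alpha^*\E'$. Comparing eigenspaces gives
\[
\cN_\rho\simeq\cN_{\rho'}^{\otimes p}(\delta_\rho),\qquad\cL_\rho|_{\delta_\rho}\simeq\cN_\rho|_{\delta_\rho}.
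\]
By (6.1), we get $\cN_\rho+w_\rho=p(\cN_{\rho'}+w_{\rho'})$ in $\mathrm{Pic}(U)_\Q$. Going around the orbit shows that $\cN_\rho+w_\rho=0$. This proves the first assertion.

The second assertion is the first one applied to $\beta$. Indeed $\cL_\tau'=\cL_\tau-\delta_\tau$, and $w_\tau$ is replaced by $\kappa P-w_\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{good}]
Drop the subscript $\sigma$, and put
\[
a=w+\delta-\kappa P,\qquad b=\kappa P-w .
\]
By Lemma \ref{ray}, $\cL-b$ is trivial on $\delta$, and $\cL-a$ is trivial on $\gamma$. Blow up the fractional ideal $\cO(-na)+\cO(-nb)$, for sufficiently divisible $n$, and normalize. We obtain a $\Q$-Cartier divisor $D=\min(a,b)$, such that $a-D$ and $b-D$ are effective with disjoint supports. By (6.1), $-\kappa P\le D\le\kappa P$.

Outside $\delta$ we have $a-b=2w-2\kappa P\le0$. Outside $\gamma$ we have $a-b=2w+(1-2\kappa)P\ge0$, since $p\ge3$. Hence the supports satisfy
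\[
|a-D|\subset|\delta|,\qquad|b-D|\subset|\gamma|.\tag{6.2}
\]
Let $\Gamma$ be an integral curve in the fiber. It lies in $|\delta|$ or in $|\gamma|$. By (6.2) and disjointness, one of two cases occurs.
\begin{itemize}
\item $\Gamma\subset|\delta|$ and $\Gamma\not\subset|b-D|$. Then $(\cL-D)\cdot\Gamma=(b-D)\cdot\Gamma\ge0$.
\item $\Gamma\subset|\gamma|$ and $\Gamma\not\subset|a-D|$. Then $(\cL-D)\cdot\Gamma=(a-D)\cdot\Gamma\ge0$.
\end{itemize}
Thus $\cL-D$ is nef on the fiber.

In the following computation, every product is intersected with $\hat M$. By (6.2) and disjointness,
\[
(\cL-b)(a-D)=(\cL-a)(b-D)=(a-D)(b-D)=0 .
\]
Therefore $(\hat L_0-D)^2=(\hat L_0-a)(\hat L_0-b)$. The product of $P$ with a vertical divisor vanishes, and $a+b=\delta$. So
\[
(\hat L_0-D)^2-\hat L_0^2=-\cL\,\delta-(w+\delta)\,w=-w^2.\tag{6.3}
\]
On the other hand, Lemma \ref{ray} and (6.1) give, for every $\tau$,
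\[
\cL_\tau P=\cL_\tau\delta_\tau+\cL_\tau\gamma_\tau=-w_\tau\delta_\tau-(w_\tau+\delta_\tau)\delta_\tau=w_\tau^2-p^2w_{\tau'}^2 .
\]
Iterating this relation yields
\[
-w_\sigma^2=\sum_{k\ge1}p^{-2k}\,\cL_{\Fr^k\sigma}P.\tag{6.4}
\]
The contribution of $v$ to $\cL_\tau\cdot P\cdot\hat M$ is $\frac{[K_v:\Q_p]}{[K:\Q]}\,d(\tau)\log p$. With these weights, the elements $\Fr_v$ are uniformly distributed in their conjugacy class. Let $D_p$ be the sum of the divisors $D$ over all $v\mid p$. Summing (6.3) and (6.4) over $v$ proves the proposition.
\end{proof}

\section{Contributions of the remaining primes}

\begin{prop}\label{bad}
Let $p\mid2d_F$. On an alteration of $\cS$ there is a Cartier divisor $D_p$, supported above $p$, such that $\cL-D_p$ is nef on the fibers above $p$.
\end{prop}

\begin{proof}
We use a theorem of Fargues \cite{Fa}, see also \cite[\S1]{PS}. There is an integer $m$, depending only on $p$, with the following property. For every finite flat commutative $p$-group scheme $\cG$ over $O_{\C_p}$, the forms $\psi^*(dz/z)$, with $\psi\in\mathrm{Hom}(\cG,\mathbb G_m)$, generate a submodule containing $p^m\omega_\cG$.

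Put $n=m+1$ and $\cG=\cA[p^n]$. After an alteration, the generic fiber of $\cG$ is constant and $K$ contains the $p^n$-th roots of unity.

Every character $\psi$ of the generic fiber extends to $\cG$. Indeed, $\cG$ is flat over a normal base, so it suffices to check this over the completed local rings in codimension one. There $\cG$ is the disjoint union of a finite flat subgroup and a subscheme of the generic fiber. On the finite subgroup, $\psi$ extends because the Cartier dual is finite.

We obtain global sections $\psi^*(dz/z)$ of $\omega_\cG=\E/p^n$, and hence of $\cL/p^n$. Let $\mathcal I\cL\subset\cL$ be the inverse image of the subsheaf they generate. After a normalized blow-up, $\mathcal I=\cO(-D_p)$.

Let $x$ be an $O_{\C_p}$-point whose generic fiber lies outside $B$. Every character of the finite part of $x^*\cG$ is the restriction of some $\psi$. By Fargues's theorem, the ideal generated by $\mathcal I$ at $x$ contains $p^m$. The reductions of such points are dense in the fibers above $p$, so $D_p\le m\,\mathrm{div}(p)$.

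It follows that $p^n\cL\subset p\,\cL(-D_p)$. Thus $\cL(-D_p)$ is generated modulo $p$ by global sections, and so it is nef there.
\end{proof}

For every prime $p$ we now put
\[
e_p=\big((\hat L_0-D_p)^2-\hat L_0^2\big)\cdot\hat M\ \in\ \Q\log p .
\]
By Proposition \ref{good}, the series $\sum_pe_p$ converges, and
\[
\sum_pe_p=T(d)\qquad\text{in }\R_{2d_F}.\tag{7.1}
\]

\section{Heights of points}

Arithmetic degrees are divided by the degree of the number field. For an abelian variety $A$, let $h^+(A)$ be the maximum of $1$ and the stable Faltings height $h_{\rm Fal}(A)$.

\begin{lemma}\label{slope}
Let $A$ be a semistable abelian variety of dimension $g$ over a number field, with a symmetric very ample line bundle $\Theta$. Give the Lie algebra of the N\'eron model the metrics defined by the Riemann forms of $\Theta$. For every submodule $W$ of rank one and every integer $n\ge2$,
\[
\adeg W\le c\,\Big(\frac{h^+(A)}n+\log n\Big),
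\]
where $c$ depends only on $g$ and $h^0(\Theta)$.
\end{lemma}

\begin{proof}
We use two known results. First, after a finite extension of the field, $(A,\Theta^n)$ has a Moret-Bailly model. This is a smooth group scheme with a metrized line bundle which is trivial along the zero section. Its module of sections $E$, with the $L^2$-norms, is semistable of slope at least $-\frac12h_{\rm Fal}(A)-c$; see \cite[\S4.2]{Bo1} and \cite[\S4.3]{Bo2}. Second, let $\rho$ be the length of a shortest nonzero period. The matrix lemma \cite[Th\'eor\`eme 1.1]{GR} bounds the average of $\rho^{-2}$ over the complex embeddings by $c\,h^+(A)$.

Let $E_k\subset E$ consist of the sections vanishing to order at least $k$ on the formal curve $\exp(W)$. Since $\Theta^n$ separates $n$-jets, $E_k/E_{k+1}$ has rank one for $0\le k\le n$. The $k$-th derivative along $W$ at the origin defines an injection
\[
\phi_k:E_k/E_{k+1}\longrightarrow W^{\otimes(-k)}.
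\]
It respects the integral structures, since invariant vector fields act on the structure sheaf of the model.

At a complex place, a section $s$ corresponds to an entire function $\vartheta$ with $\|s(z)\|=|\vartheta(z)|e^{-\pi n|z|^2/2}$. The ball $|z|\le2$ covers each point of the torus at most $(1+4/\rho)^{2g}$ times. Cauchy's inequality and the mean value inequality give
\[
|\phi_k(s)|\le k!\sup_{|z|\le1}|\vartheta|\le c\,k!\,e^{2\pi n}(1+4/\rho)^g\,\|s\|_{L^2}.
\]
Hence $\adeg(E_k/E_{k+1})\le-k\,\adeg W+c\,(n\log n+h^+(A))$. Sum over $0\le k\le n$, and apply semistability to the quotient $E/E_{n+1}$. Dividing by $n+1$, we obtain
\[
-\tfrac12h_{\rm Fal}(A)-c\le-\tfrac n2\,\adeg W+c\,(n\log n+h^+(A)).\qedhere
\]
\end{proof}

\begin{prop}\label{points}
For $0<\ep<\frac12$ and every $x\in S(\bar\Q)$,
\[
h_{\hat L_0}(x)+\ep\,h_{\hat H}(x)\ge-C\log(1/\ep).
\]
\end{prop}

\begin{proof}
Over each component of $B$, the family is a torus, which splits over a finite cover. So $L$ is torsion on that component, and $h_{\hat L_0}$ is bounded on $B$.

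Suppose that $x\notin B$. The dual of $x^*\cL$ is a submodule $W$ of the Lie algebra of the N\'eron model of $A_x$. Choose $\Theta$ in six times the class of the polarization. Since $\varphi$ is bounded above,
\[
h_{\hat L_0}(x)\ge h_{\hat L}(x)-C\ge-\adeg W-C .
\]
The same upper bound, applied to all eigenbundles, gives $h^+(A_x)\le C(1+h_{\hat H}(x))$. Now apply Lemma \ref{slope}, with $n$ a sufficiently large constant multiple of $1/\ep$, rounded up.
\end{proof}

\Part{Part IV. Computations: analytic}

\section{Archimedean contributions}

The Hodge index theorem does not apply directly to the singular metric. We need a continuous approximation with good control of its size.

\begin{prop}\label{reg}
For small $\ep>0$ there are continuous functions $\varphi_\ep$ on $\cS(\C)$ such that
\[
\theta+\ep\varpi+dd^c\varphi_\ep\ge0,\qquad|\varphi_\ep|\le C\log(1/\ep),
\]
and $\hat L_0(\varphi_\ep)^2\cdot\hat M\to\hat L^2\cdot\hat M$ as $\ep\to0$.
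\end{prop}

\begin{proof}
Choose finitely many coordinate balls $V_j\Subset U_j\Subset U'_j$, such that the $V_j$ cover $\cS(\C)$. Write $\theta=dd^c\rho_j$ on $U'_j$. Then $u_j=\rho_j+\varphi$ is plurisubharmonic. For $0<r\le r_0$ and $z$ near $\bar U_j$, put
\[
u_j^r(z)=\sup_{|z'-z|\le r}u_j(z').
\]
This function is continuous and plurisubharmonic in $z$. It is increasing and convex in $\log r$.

Every ball of radius $r$ contains a point at distance at least $r/C$ from $B$. Lemma \ref{growth} therefore gives
\[
-C\log\log(1/r)\le u_j^r\le C.\tag{9.1}
\]
Put $\eta=\log\log(1/r)/\log(1/r)$. For fixed $A>1$ and small $r$, convexity and (9.1) imply
\[
0\le u_j^{Ar}-u_j^r\le\frac{\log A}{\log(r_0/r)}\,(u_j^{r_0}-u_j^r)\le C\eta .
\]
The coordinate changes and the functions $\rho_j$ are Lipschitz. So the functions $\varphi_j^r=u_j^r-\rho_j$ satisfy $|\varphi_j^r-\varphi_k^r|\le C_0\eta$ on $\bar U_j\cap\bar U_k$, for some constant $C_0$.

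Choose smooth functions $0\le\xi_j\le1$, equal to $1$ on $V_j$ and with compact support in $U_j$. Take $\log(1/r)=\ep^{-2}$, and put
\[
\varphi_\ep(z)=\max_{j:\,z\in U_j}\big(\varphi_j^r(z)+2C_0\eta\,\xi_j(z)\big).
\]
Near $\partial U_j$ the $j$-th term is not the largest. Hence $\varphi_\ep$ is continuous, and $\theta+dd^c\varphi_\ep\ge-C\eta\varpi\ge-\ep\varpi$ for small $\ep$. Taking the maximum with its conjugate, we may assume that it is invariant under complex conjugation. The bound for $|\varphi_\ep|$ follows from (9.1). Moreover $\varphi\le\varphi_\ep\le C$, and $\varphi_\ep\to\varphi$ pointwise outside $B$.

By (3.3), it remains to show that $\varphi_\ep\to\varphi$ in the Sobolev space $W^{1,2}$. Convergence in $L^2$ follows by dominated convergence. The function $f=\varphi_\ep-\varphi$ is nonnegative and lies in $W^{1,2}$, and $-dd^cf\le\mu+\ep\varpi$. Test this inequality against $\min(f,k)\,\varpi$, and let $k\to\infty$. This gives
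\[
\int df\wedge d^cf\wedge\varpi\le\int f\,(\mu+\ep\varpi)\wedge\varpi .
\]
The right side tends to $0$ by dominated convergence, since $0\le f\le C-\varphi$ and $\varphi$ is integrable for the Poincar\'e volume.
\end{proof}

\section{Passage to the limit}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{reg}, $L$ is nef. It is not numerically trivial, so $L\cdot H>0$.

Let $\ep$ be a small positive rational number with $1/\ep>2d_F$. Choose an alteration on which all the divisors $D_p$ with $p\le1/\ep$ are defined. On it, put
\[
\hat L_\ep=\hat L_0(\varphi_\ep)-\sum_{p\le1/\ep}D_p .
\]
Corrections at different places do not intersect. Hence, by Proposition \ref{reg},
\[
\lim_{\ep\to0}\hat L_\ep^2\cdot\hat M=\hat L^2\cdot\hat M+\sum_pe_p.\tag{10.1}
\]
In view of (7.1), it suffices to show that this limit is zero.

Let $\Lambda=C_1\log(1/\ep)$, where $C_1$ is a large constant, and put
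\[
\hat N=\hat L_\ep(\Lambda)+\ep\hat H .
\]
We claim that $\hat N$ is nef. On the fibers above $p\le1/\ep$, this follows from Propositions \ref{good} and \ref{bad}. On the other fibers it follows from Lemma \ref{hasse}(i). The curvature is positive by Proposition \ref{reg}.

For heights, note that
\[
\sum_{p\le1/\ep}\frac{\log p}{p-1}\le C\log(1/\ep).
\]
So the vertical arithmetic divisor $\hat L_\ep-\hat L_0$ lies between $-V$ and $V$, where $V$ comes from $\mathrm{Spec}\,\Z$ and has degree at most $C\log(1/\ep)$. By Proposition \ref{points}, all points have nonnegative $\hat N$-height once $C_1$ is large. This proves the claim. Also $N=L+\ep H$ is big.

The same two-sided bound shows that
\[
\big|(\hat N-\hat L_0-\ep\hat H)\cdot\hat M_1\cdot\hat M_2\big|\le C\Lambda\,(M_1\cdot M_2)
\]
whenever $\hat M_1$ and $\hat M_2$ are nef. Any smoothly metrized bundle on $\cS$ is a difference of nef ones. Applying the inequality twice, the second time with $\hat M_2=\hat N$, we find that for fixed smoothly metrized bundles on $\cS$,
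\[
\hat N\cdot\hat M_1\cdot\hat M_2=O(\Lambda),\qquad\hat N^2\cdot\hat M_1=O(\Lambda).\tag{10.2}
\]

Now put
\[
\hat X=\hat N-t\hat H,\quad t=\frac{N^2}{N\cdot H},\qquad\qquad\hat Y=\hat M-u\hat H,\quad u=\frac{N\cdot M}{N\cdot H}.
\]
Then $X\cdot N=Y\cdot N=0$. Both $t$ and $u$ are $O(\ep)$, because $L^2=L\cdot M=0$. Since $\hat N^3\ge0$ and $\hat H^2\cdot\hat N\ge0$, the estimates (10.2) give
\[
-\hat X^2\cdot\hat N\le2t\,\hat N^2\cdot\hat H=O(\ep\Lambda),\qquad-\hat Y^2\cdot\hat N=O(\Lambda).
\]
By Theorem \ref{index} and the Cauchy--Schwarz inequality,
\[
\hat X\cdot\hat Y\cdot\hat N=O(\ep^{1/2}\Lambda).
\]
By (10.2), the left side equals $\hat N^2\cdot\hat M+O(\ep\Lambda)$. Finally,
\[
\hat L_\ep^2\cdot\hat M=(\hat N-\ep\hat H)^2\cdot\hat M-2\Lambda\,(L\cdot M)=\hat N^2\cdot\hat M+O(\ep\Lambda).
\]
Hence $\hat L_\ep^2\cdot\hat M=O(\ep^{1/2}\log(1/\ep))$, and the limit (10.1) vanishes.
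\end{proof}

\begin{remark}
The Shimura curves of \cite{KRY1} give a check on the coefficients of $\log p$ in Theorem A. Let $D$ be the discriminant of the quaternion algebra. Choose a real quadratic field $F$ in which every $p\mid D$ is inert, and call its embeddings $\sigma$ and $\bar\sigma$.

Away from $d_F$, the sum $\hat\omega_\sigma+\hat\omega_{\bar\sigma}$ is twice the Hodge bundle $\hat\omega$ with its natural metric. Up to a bundle from the base, their difference is $2V$, where $V$ consists of alternate components of the bad fibers. Each component above $p$ has $p+1$ double points and $\omega$-degree $p-1$ \cite[Proposition 11.1]{KRY1}. This determines $V^2$, and Theorem A gives, in $\R_{2d_F}$,
\[
\langle\hat\omega,\hat\omega\rangle=-\deg(\omega)\Big(1+2\frac{\zeta'(-1)}{\zeta(-1)}-\frac12\sum_{p\mid D}\frac{p+1}{p-1}\log p\Big).
\]
This agrees with the value obtained in \cite{KRY2}.
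\end{remark}

\section{Hyperbolic metrics}

Let $C^\circ$ be a hyperbolic curve over $\bar\Q\subset\C$. We say that it has a \emph{modular embedding} if some finite \'etale cover carries an abelian scheme of dimension $g$ with an action of $O$, such that the period map of the $\sigma$-eigenspace identifies the universal cover with $\mathfrak H$.

Teichm\"uller curves are defined over $\bar\Q$ and have modular embeddings, with $F$ the trace field, by a theorem of M\"oller \cite{M1}. The abelian scheme is an isogeny factor of the family of Jacobians. For a curve generated by a quadratic differential, one first passes to the canonical double cover.

Replace $C^\circ$ by a cover over which the abelian scheme exists and the monodromy at the cusps is unipotent. Kontsevich's formula, in the form proved in \cite{BM}, expresses the Lyapunov exponents as
\[
\lambda_\tau=\deg\omega_\tau/\deg\Omega.\tag{11.1}
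\]

\begin{proof}[Proof of Theorem B]
The Gauss--Manin connection defines the algebraic Kodaira--Spencer map
\[
\mathrm{KS}:\omega_\sigma\longrightarrow\Omega,\qquad\alpha\otimes\beta\longmapsto\beta(\nabla\alpha).
\]
At any complex place, let $t$ be the period map and $y=\mathrm{Im}\,t$. For the eigenform $dz$ with periods $t$ and $1$, we have $\nabla dz=(dz-d\bar z)\,dt/(2iy)$. By (2.1), for a local section $s$ of $\omega_\sigma$,
\[
\mathrm{KS}(s)=f\,dt\qquad\text{with}\qquad2y\,|f|=\|s\|.\tag{11.2}
\]
If $s$ is a local generator, then $\|s\|/y$ is bounded above and below, also at a cusp. So $\mathrm{KS}$ is an isomorphism on $C$ if and only if $dt$ generates $\Omega^1_C(\log B)$ everywhere.

This condition holds at the place where $t$ is the uniformizing variable. Since $\mathrm{KS}$ is algebraic, it then holds at every complex place. Consequently, at each place $|dt|/y$ is a smooth metric of curvature $-1$ on $C^\circ$. At each cusp the coefficient of $\log q$ in (2.2) is nonzero, so this metric is complete. It is therefore the hyperbolic metric.

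Thus (11.2) shows that $\mathrm{KS}$ is an isometry $\hat\omega_\sigma\simeq\hat\Omega$ on the generic fiber, at all complex places. By (c) of section 1, the family extends over an alteration of an integral model of $C$. A change of model alters the self-intersection by a rational combination of logarithms of primes. Theorem B now follows from Theorem A and (11.1), after division by $\deg\Omega$.
\end{proof}

\end{document}
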